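\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\real}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HHH}{\mathbb{H}^3}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bA}{\overline{\mathcal{A}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\db}{\bar\partial}
\newcommand{\rt}{\rho^{(2)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
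\title{Sutured manifolds, $\ell^2$-torsion and volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $\ell^2$-torsion of a taut sutured 3-manifold from its hyperbolic geometry. The number $-\rho^{(2)}(M,R_-)$ is $\Vol(M)/6\pi$ minus a defect, which is given by a determinant of the Beurling transform. The defect is positive as soon as a hyperbolic piece of $M$ has geodesic boundary, so the expected volume formula fails. We also extend the L\"uck--Schick theorem to geometrically finite manifolds with quasi-Fuchsian boundary, where the volume is replaced by the renormalized volume. Finally we prove a doubling inequality for $\ell^2$-torsion. It gives lower bounds in terms of volume and shows that the constant $1/6\pi$ is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Cutting a 3-manifold along an oriented surface leaves a manifold $M$ whose boundary has a positive part $R_+$, a negative part $R_-$, and some annuli and tori $\gamma$. Such an object is a sutured manifold in the sense of Gabai. It is \emph{taut} when $R_\pm$ have minimal complexity in their homology class. We call $M$ \emph{admissible} if it is connected and irreducible, $\pi_1(M)$ is infinite, and the components of $\gamma$ and $R_\pm$ are $\pi_1$-injective.

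Herrmann \cite{He} proved that an admissible $M$ is taut exactly when $(M,R_-)$ is $\ell^2$-acyclic. In that case there is an $\ell^2$-torsion $\rt(M,R_-)\in\R$, and he asked what topological and geometric information it contains. For $R_\pm=\emptyset$ the answer is the formula $-\rt(M)=\Vol(M)/6\pi$ of L\"uck and Schick \cite{LS}. If $M$ comes from cutting $N$ along a norm minimizing surface dual to $\phi$, then Duan \cite{Du} showed that $\exp(-\rt(M,R_-))$ is the leading coefficient $C(N,\phi)$ of the $L^2$-Alexander torsion, and that it depends only on the guts. Liu \cite{Li} had suggested that this coefficient measures a volume of the guts. Ben Aribi, Friedl and Herrmann \cite[\S1.2]{BFH} expected the L\"uck--Schick formula to extend to such pairs.

We determine $\rt(M,R_-)$ for every admissible taut $M$. Recall that $M$ splits along annuli and tori into Seifert pieces, $I$-bundles, and hyperbolic pieces $W$ of finite volume whose boundary is totally geodesic and lies in $R_+\cup R_-$. Let $\Vol(M)$ be the total volume of the hyperbolic pieces. The domain of discontinuity of $\pi_1(W)$ is a union of round discs, one for each lift of a geodesic boundary component. Let $\Omega_\pm\subset\C$ be the union of the discs which belong to $R_\pm$. Write $\cA(U)$ and $\bA(U)$ for the spaces of holomorphic and antiholomorphic $L^2$ one-forms on $U$. The Beurling transform gives a morphism of Hilbert $\mathcal N(\pi_1W)$-modules
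\[
K_W\colon\bA(\Omega_+)\to\cA(\Omega_-),\qquad (K_W\psi)(z)=-\frac1\pi\int_{\Omega_+}\frac{\psi(w)}{(z-w)^2}\,dA(w).
\]
Finally, let $\theta(W)$ be the proportion, by area, of those points in the positive geodesic boundary of $W$ whose inward normal geodesic next meets the boundary in $R_-$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $(M,R_+,R_-,\gamma)$ be an admissible taut sutured manifold. Then $K_W$ is a weak isomorphism for every hyperbolic piece $W$, and
\[
-\rt(M,R_-)=\frac{\Vol(M)}{6\pi}+\sum_W\log\det K_W,
\]
where $\det$ is the Fuglede--Kadison determinant. If $W$ has non-empty geodesic boundary, then
\[
\log\det K_W\le\tfrac14\,|\chi(R_+\cap W)|\cdot\log\theta(W)<0.
\]
In particular $-\rt(M,R_-)=\Vol(M)/6\pi$ holds if and only if no hyperbolic piece has geodesic boundary.
\end{theorem}

\begin{rem}
The weak inequality $-\rt(M,R_-)\le\Vol(M)/6\pi$ can also be extracted from \cite{Li,Du} by doubling $M$. The content of the theorem is the identity and the strict inequality.
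\end{rem}

Behind this lies a version of the L\"uck--Schick theorem in infinite volume. A hyperbolic manifold $\HHH/\Gamma$ of infinite volume is usually not $\ell^2$-acyclic, so its torsion depends on a norm on cohomology. The Dirichlet energy on the sphere at infinity supplies one. We call the resulting torsion $\rt(\Gamma)$; see Definition~\ref{def:torsion}.

\begin{theorem}\label{thm:VR}
Let $\Gamma$ be a torsion-free, non-elementary, geometrically finite Kleinian group whose conformal boundary is incompressible and has no accidental parabolics. Let $V_R(\Gamma)$ be the renormalized volume of $\HHH/\Gamma$. Then
\[
\rt(\Gamma)=-\frac{V_R(\Gamma)}{6\pi}.
\]
\end{theorem}

Our third result bounds the torsion from the other side. Suppose that a closed $\pi_1$-injective surface $F$ without sphere components, in the interior of $M$, divides $M$ into parts $M_1$ and $M_2$. The parts may be disconnected, but each component of $F$ has to be adjacent to both. Let $D_FM_i$ be the double of $M_i$ along $F$. It is a sutured manifold, with two copies of $R_\pm\cap M_i$ as its positive and negative boundary.

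\begin{theorem}\label{thm:double}
Let $M=M_1\cup_FM_2$ be an admissible sutured manifold. If $D_FM_1$ and $D_FM_2$ are taut, then $M$ is taut and
\[
-\rt(M,R_-)\ \ge\ -\tfrac12\rt(D_FM_1,R_-)-\tfrac12\rt(D_FM_2,R_-).
\]
\end{theorem}

For closed $M$ this is the volume inequality of Agol, Storm and Thurston \cite{AST} for separating surfaces. Their proof uses the Ricci flow, and ours uses an inequality for determinants. For sutured manifolds we obtain the following applications.

\begin{cor}\label{cor:two}
In the situation of Theorem~\ref{thm:double}, suppose that $D_FM_1$ is taut and that $M_2$ is disjoint from $R_\pm$. Then
\[
\frac{\Vol(D_FM_2)}{12\pi}\ \le\ -\rt(M,R_-)\ \le\ \frac{\Vol(M)}{6\pi}.
\]
\end{cor}

\begin{cor}\label{cor:sharp}
There are compact hyperbolic taut sutured manifolds $X_k$ with totally geodesic boundary of a fixed topological type, such that $\Vol(X_k)\to\infty$ and
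\[
-\rt(X_k,R_-)=\Vol(X_k)/6\pi+O(1).
\]
There are also closed hyperbolic 3-manifolds $N_k$ and non-zero classes $\phi_k\in H^1(N_k;\Z)$ of constant Thurston norm, such that $\Vol(N_k)\to\infty$ and $\log C(N_k,\phi_k)=\Vol(N_k)/6\pi+O(1)$.
\end{cor}

Theorem~\ref{thm:VR} has non-equivariant relatives. Schiffer \cite{Sf} found that the Fredholm determinant of a plane domain varies by a Schwarzian derivative, and we adapt his computation in Section~\ref{sec:VR}. Takhtajan and Teo \cite{TT} identified that determinant with the universal Liouville action, which is a renormalized volume by \cite{BBVW}; see also \cite{Luo} for multiply connected domains. McIntyre and Teo \cite{MT} related the Liouville action of quasi-Fuchsian groups to determinants of Laplacians. Our gluing argument is modelled on the non-backtracking operator of \cite{Bs}. The proof of Theorem~\ref{thm:double} uses the subordination equations of free probability \cite{Vo,BMS} and was suggested by the Bethe lower bound for permanents \cite{Gu}. Its statement resembles the topological Cauchy--Schwarz inequality of \cite{CFW}.

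\subsection*{Outline of the content}
Section~\ref{sec:def} collects definitions and quoted results. Section~\ref{sec:basics} describes the $\ell^2$-cohomology of a Kleinian group by functions on the sphere. Theorems~\ref{thm:main}, \ref{thm:VR} and \ref{thm:double} are proved in Sections~\ref{sec:proof}, \ref{sec:VR} and \ref{sec:double}, and the corollaries in Section~\ref{sec:app}.

\section{Definitions}\label{sec:def}

\subsection{Sutured manifolds}\label{sub:sut}
We follow the conventions of \cite{He}. Thus $M$ is compact and oriented, and every annulus of $\gamma$ joins $R_+$ to $R_-$. The manifold is taut if it is irreducible and $R_\pm$ are incompressible and minimize $\chi_-$ in their class in $H_2(M,\gamma;\Z)$. Here $\chi_-$ is the sum of $\max\{-\chi,0\}$ over the components.

\begin{theorem}\cite[Theorem 1.1]{He}\label{thm:herr}
An admissible sutured manifold is taut if and only if $(M,R_-)$ is $\ell^2$-acyclic.
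\end{theorem}

The hypothesis $\chi(R_+)=\chi(R_-)$ of \cite{He} follows from either condition.

By the characteristic splitting and Thurston's hyperbolization theorem \cite{Bo,Ka}, an admissible $M$ can be cut along disjoint $\pi_1$-injective tori and annuli, with the boundaries of the annuli in $R_+\cup R_-$, into pieces $W$ of three types.
\begin{enumerate}
\item Seifert manifolds which meet $R_\pm$ in annuli and tori.
\item $I$-bundles over surfaces of negative Euler characteristic which meet $R_+\cup R_-$ in the associated $\partial I$-bundle.
\item Hyperbolic pieces. Let $\partial_0W$ be the union of the components of $W\cap(R_+\cup R_-)$ of negative Euler characteristic. After the remaining annuli and tori in $\partial W$ are removed, $W$ has a complete hyperbolic metric of finite volume in which $\partial_0W$ is totally geodesic.
\end{enumerate}
The sum $\Vol(M)$ of the volumes of the pieces of type (3) is half the volume of the double of $M$ along $R_+\cup R_-$.

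\subsection{$\ell^2$-torsion}
Our reference is \cite{Lu}. For a morphism $f$ of finitely generated Hilbert modules we put $\ld f=\log\det f$ if $f$ is injective, and $\ld f=-\infty$ otherwise. The function $\ld$ is additive for compositions of weak isomorphisms and invariant under induction \cite[Theorem 3.14]{Lu}.

Let $(X,Y)$ be a finite CW-pair. We write $H^k(X,Y)$ for its reduced $\ell^2$-cohomology, with the norm coming from the cells. All subcomplexes below are $\pi_1$-injective and carry the coefficients of the ambient space. We put
\[
T(X,Y)=-\rt(X,Y)=\sum_k(-1)^{k+1}\log\det(d^k),
\]
whether or not the cellular $\ell^2$-cochain complex $(C^*,d^*)$ is acyclic. For disconnected spaces we sum over the components. We use the following facts.

\begin{enumerate}[label=(T\arabic*)]
\item Groups of compact 3-manifolds are residually finite. Hence $\log\det\ge0$ for every matrix over their integral group rings, and $T$ is finite \cite{Sc01}.
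\item Let $0\to C'\to C\to C''\to0$ be the sequence of a pair or a triple, or a Mayer--Vietoris sequence, with all cohomology in degree one. If $C'$ is acyclic, then $p\colon H^1(C)\to H^1(C'')$ is a weak isomorphism and
\[T(C)=T(C')+T(C'')-\ld p.\]
If $C''$ is acyclic, then $\nu\colon H^1(C')\to H^1(C)$ is a weak isomorphism and $T(C)=T(C')+T(C'')+\ld\nu$ \cite[Theorem 3.35]{Lu}.
\item If the cohomology lies in degree one and $j\colon V\to H^1(X,Y)$ is a weak isomorphism, then $T(X,Y)-\ld j$ is invariant under subdivision and simple homotopy equivalence \cite[Theorems 3.35 and 3.96]{Lu}.
\item Circles, annuli, tori and aspherical Seifert manifolds are acyclic with $T=0$. If $M$ is an irreducible 3-manifold with infinite fundamental group, then its cohomology lies in degree one and has dimension $-\chi(M)$. If moreover $\partial M$ is empty or consists of incompressible tori, then $T(M)=\Vol(M)/6\pi$. See \cite[Chapters 3 and 4]{Lu} and \cite{LS}.
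\end{enumerate}

\subsection{Renormalized volume}
From now on a \emph{Kleinian group} is a group $\Gamma$ as in Theorem~\ref{thm:VR}. The components of its domain of discontinuity $\Omega$ are quasidiscs. If $\Omega\ne\emptyset$, the limit set $\Lambda$ has area zero \cite{Ah}, and we choose coordinates with $\infty\in\Lambda$. The manifold $\HHH/\Gamma$ is the interior of a compact manifold $M$ with $\partial M=\partial_0M\cup P$. Here $P$ is the parabolic locus, and $\partial_0M$ is identified with a compact core of $\Omega/\Gamma$.

The renormalized volume $V_R(\Gamma)$ is the finite part of the volume of $\HHH/\Gamma$, taken with respect to the hyperbolic metric on $\Omega/\Gamma$. See \cite{KS}, and \cite{GMR} for the case with cusps. We normalize it to vanish on Fuchsian groups; other conventions differ by a multiple of $\chi(M)$. Only two properties are needed.

\begin{enumerate}[label=(V\arabic*)]
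\item Cut $\HHH/\Gamma$ into a part of finite volume and one end $E$ for each component of $\Omega/\Gamma$. Then $V_R(\Gamma)$ is the volume of the first part plus a sum of terms $V(E)$, each of which depends only on the isometry type of $E$. This is immediate from the definition.
\item Let $g$ be a Riemann map to the unit disc on each component of $\Omega$, and $Sg$ its Schwarzian derivative. The derivative of $V_R$ in the direction of a Beltrami differential $\mu$ is
\[
dV_R(\mu)=-\real\int_{\Omega/\Gamma}Sg\cdot\mu\,dA.
\]
This is \cite{KS} and \cite[Theorem 2]{GMR}, where it is written in terms of the trace-free second fundamental form at infinity, $\real(Sg\,dz^2)$.
\end{enumerate}

\section{Basics of $\ell^2$-torsion of Kleinian groups}\label{sec:basics}

We start with a criterion for a determinant to equal one. It will be used twice.

\begin{lemma}\label{lem:brown}
Let $S$ lie in a von Neumann algebra with a faithful normal finite trace. Suppose that $\tr S^n=0$ for all $n\ge1$ and that $\tr(S^{*n}S^n)$ is bounded. Then $\ld(1-S)=0$.
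\end{lemma}

\begin{proof}
Let $\sigma$ be the Brown measure of $S$. By \cite{Br} we have
\[
\ld(1-S)=\int\log|1-\lambda|\,d\sigma,\quad \int\lambda^n d\sigma=\tr S^n,\quad \int|\lambda|^{2n}d\sigma\le\tr(S^{*n}S^n).
\]
Hence $\sigma$ is supported in the closed unit disc. For $|\lambda|<1$ let $\omega_\lambda$ be harmonic measure on the unit circle, and for $|\lambda|=1$ let it be the point mass. The non-constant Fourier coefficients of $\int\omega_\lambda\,d\sigma(\lambda)$ vanish, so this measure is uniform. We have $\log|1-\lambda|=\int\log|1-\zeta|\,d\omega_\lambda(\zeta)$, and the integrand is bounded above. By Tonelli's theorem $\ld(1-S)$ is a multiple of the mean of $\log|1-\zeta|$ over the circle, which is zero.
\end{proof}

\subsection{Surfaces}
Let $\Delta/G$ be a hyperbolic surface of finite area, and let $F$ be a triangulated compact core. Let $\cH(\Delta)=\cA(\Delta)\oplus\bA(\Delta)$ be the space of harmonic $L^2$ one-forms, with $\|\alpha\|^2=\int\alpha\wedge*\bar\alpha$. The Bergman kernel has density $1/4\pi$ with respect to hyperbolic area. So each summand has $G$-dimension $|\chi(F)|/2$. By the mean value inequality, integration over edges is a bounded map $j_F\colon\cH(\Delta)\to H^1(F)$.

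\begin{lemma}\label{lem:surface}
The map $j_F$ is a weak isomorphism, and $\ld j_F=T(F)$.
\end{lemma}

\begin{proof}
Let $C^\vee$ be the cochain complex of $(F,\partial F)$ built from the dual cells. It is the adjoint of the cochain complex of $F$ with the degrees reversed, so $T(C^\vee)=-T(F)$. By (T2)--(T4), the natural map $\nu\colon H^1(C^\vee)\to H^1(F)$ is a weak isomorphism with $\ld\nu=T(F)-T(C^\vee)=2T(F)$.

By the $L^2$ de Rham theorem \cite{Do,Sc96}, a class $b\in H^1(C^\vee)$ is represented by a closed $L^2$ form $\beta$ supported in the interior of $\widetilde F$. Extend $\beta$ by zero to $\Delta$, and let $i(b)\in\cH(\Delta)$ be its harmonic part. Then $\beta-i(b)$ is an $L^2$ limit of differentials of compactly supported functions. This has two consequences. First, $j_F\circ i=\nu$. Second, for $\alpha\in\cH(\Delta)$ the number $\int_\Delta\alpha\wedge i(b)=\int_{\widetilde F}\alpha\wedge\beta$ is the Poincar\'e pairing of $j_F\alpha$ with $b$.

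The wedge pairing identifies $\cH(\Delta)$ isometrically with its dual, and the Poincar\'e pairing identifies $H^1(C^\vee)$ isometrically with the dual of $H^1(F)$. So $i$ is the transpose of $j_F$, up to sign. Since $\nu$ has dense image, so does $j_F$. The dimensions agree, so $j_F$ is a weak isomorphism and $\ld\nu=2\ld j_F$.
\end{proof}

\subsection{The Dirichlet space}
Let $\cD$ be the Sobolev space $W^{1,2}(S^2;\C)$ modulo constants, with the conformally invariant norm
\[
\|u\|^2=\tfrac12\|du\|^2=\|\partial u\|^2=\|\db u\|^2.
\]
The maps $\partial$ and $\db$ are unitary from $\cD$ onto the $L^2$ forms of type $(1,0)$ and $(0,1)$. The composite $\partial\db^{-1}$ is the Beurling transform.

Let $\Gamma$ be a Kleinian group with $\Omega\ne\emptyset$. Let $Z_\Gamma$ be the closure of $C_c^\infty(\Omega)$ in $\cD$, and let $L_\Gamma\cong\cD/Z_\Gamma$ be its orthogonal complement. Thus $L_\Gamma$ consists of the functions which are harmonic on $\Omega$. Since $\Lambda$ has area zero, the maps
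\[
\db\colon L_\Gamma\to\bA(\Omega),\qquad \partial\colon L_\Gamma\to\cA(\Omega),\qquad K=\partial\db^{-1}\colon\bA(\Omega)\to\cA(\Omega)
\]
are unitary. In particular $\dim L_\Gamma=|\chi(\partial_0M)|/2=-\chi(M)$.

Triangulate $M$. To the vertices $p$ of $\widetilde M$ assign, $\Gamma$-equivariantly, probability measures $m_p$ with bounded density and compact support in $\Omega$. For $u\in\cD$ put $U(p)=\int u\,dm_p$.

\begin{lemma}\label{lem:sample}
The rule $u\mapsto[dU]$ defines a bounded map $\cD\to H^1(M)$. It does not depend on the measures $m_p$ and it vanishes on $Z_\Gamma$. The induced map $j_\Gamma\colon L_\Gamma\to H^1(M)$ is a weak isomorphism with $\ld j_\Gamma>-\infty$.
\end{lemma}

\begin{proof}
Let $m,m'$ be probability measures with bounded densities, supported in a compact set $E\subset\Omega$. We claim that
\begin{equation}\label{eq:sample}
\sum_{\eta\in\Gamma}\Big|\int u\circ\eta\,dm-\int u\circ\eta\,dm'\Big|^2\le C\|u\|^2 .
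\end{equation}
Use the round metric, and let $h$ be the maximal function of $|\nabla u|$. Then $\|h\|_2\le C\|u\|$, and $|u(z)-u(w)|\le C\,d(z,w)(h(z)+h(w))$ almost everywhere \cite{Ha}. For chordal distance, $d(\eta z,\eta w)^2=|\eta'(z)||\eta'(w)|\,d(z,w)^2$. The ratio $|\eta'(z)|/|\eta'(w)|$ is bounded for $z,w\in E$ and $\eta\in\Gamma$, because orbits in $\HHH$ accumulate only on $\Lambda$. So the term of $\eta$ in \eqref{eq:sample} is at most
\[C\int_Eh(\eta z)^2|\eta'(z)|^2=C\int_{\eta E}h^2.\]
The sets $\eta E$ have bounded overlap, and \eqref{eq:sample} follows.

Applied to the two ends of each of the finitely many orbits of edges, \eqref{eq:sample} gives $\|dU\|\le C\|u\|$. Applied to two choices of measures, it shows that $U$ changes by an $\ell^2$ function. If $u\in C_c^\infty(\Omega)$, then $U$ has finite support. This proves the first two sentences.

For a vertex $p$ on $\partial_0\widetilde M\subset\Omega$, take $m_p$ to be normalized area on a hyperbolic disc about $p$. Then $U(p)=u(p)$ for $u\in L_\Gamma$. So if $F$ is a union of components of $\partial_0M$ with corresponding set $\Omega_F\subset\Omega$, the restriction $r_F\colon H^1(M)\to H^1(F)$ satisfies
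\begin{equation}\label{eq:restrict}
r_F\,j_\Gamma(u)=j_F(du|_{\Omega_F}),
\end{equation}
where $j_F$ is induced up to $\Gamma$. Take $F=\partial_0M$. Then $u\mapsto du|_\Omega$ is a multiple of an isometry, and $r_F$ is bounded. Hence $j_\Gamma$ is injective, and after rescaling its spectral density function is bounded by that of $j_F$. Lemma~\ref{lem:surface} gives $\ld j_\Gamma>-\infty$. By (T4) the dimensions agree, so $j_\Gamma$ is a weak isomorphism.
\end{proof}

\begin{defn}\label{def:torsion}
We put $T(\Gamma)=T(M)-\ld j_\Gamma$ and $\rt(\Gamma)=-T(\Gamma)$. If $\Omega=\emptyset$ we put $T(\Gamma)=T(M)$.
\end{defn}

By (T3) this does not depend on the triangulation. It is unchanged when $\Gamma$ is conjugated by a reflection. If $\Gamma$ is Fuchsian, then $u\mapsto du|_\Delta$ is an isometry from $L_\Gamma$ onto $\cH(\Delta)$ for either disc $\Delta$. So Lemma~\ref{lem:surface} shows that
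\begin{equation}\label{eq:fuchs}
T(\Gamma)=0\quad\text{for Fuchsian }\Gamma.
\end{equation}

\begin{prop}\label{prop:pair}
Divide the components of $\partial_0M$ into two sets $R_+$ and $R_-$, and let $\Omega=\Omega_+\sqcup\Omega_-$ accordingly. Let $K_{-+}\colon\bA(\Omega_+)\to\cA(\Omega_-)$ be the corresponding block of $K$. Then $(M,R_-)$ is acyclic if and only if $K_{-+}$ is a weak isomorphism, and in that case
\[
T(M,R_-)=T(\Gamma)+\ld K_{-+}.
\]
\end{prop}

\begin{proof}
Identify $L_\Gamma$ with $\bA(\Omega_+)\oplus\bA(\Omega_-)$ by $\db$. The map $p(u)=du|_{\Omega_-}$ to $\cA(\Omega_-)\oplus\bA(\Omega_-)$ becomes
\[
p(\psi_+,\psi_-)=(K_{-+}\psi_++K_{--}\psi_-,\ \psi_-).
\]
It is triangular. So $p$ is a weak isomorphism exactly when $K_{-+}$ is, and then $\ld p=\ld K_{-+}$. The pair $(M,R_-)$ is acyclic exactly when $r=r_{R_-}$ is a weak isomorphism, and $rj_\Gamma=j_{R_-}p$ by \eqref{eq:restrict}. This proves the first claim. By (T2),
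\[
T(M,R_-)=T(M)-T(R_-)+\ld r=T(\Gamma)-\big(T(R_-)-\ld j_{R_-}\big)+\ld p.
\]
The bracket vanishes by Lemma~\ref{lem:surface}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{A gluing formula}
Let $N=\HHH/G$ have finite volume. Let $F\subset N$ be a properly embedded $\pi_1$-injective surface of finite type which cuts $N$ into connected parts $M_1$ and $M_2$, with every component of $F$ adjacent to both. Assume that the components of $F$ have quasi-Fuchsian groups $Q_1,\dots,Q_s$, without accidental parabolics. Put $\Gamma_i=\pi_1(M_i)<G$.

\begin{prop}\label{prop:glue}
The groups $\Gamma_i$ are Kleinian groups in our sense, and
\begin{align*}
V_R(\Gamma_1)+V_R(\Gamma_2)&=\Vol(N)+\textstyle\sum_kV_R(Q_k),\\
T(\Gamma_1)+T(\Gamma_2)&=\Vol(N)/6\pi+\textstyle\sum_kT(Q_k).
\end{align*}
\end{prop}

\begin{proof}
The manifold $\HHH/\Gamma_i$ is obtained from $M_i$ by attaching one of the two ends of $\HHH/Q_k$ along each component of $F$. The other end is attached to $M_{3-i}$. This proves the first claim and, by (V1), the first formula.

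Consider the Bass--Serre tree of the splitting, with stabilizers $\Gamma_v$ and $\Gamma_e$. Write $L_v,L_e,j_v,j_e$ for the objects attached to these groups. Let $a$ be an oriented edge with origin $v$ and underlying edge $e$. Let $\Delta_a$ be the component of $\Omega(\Gamma_e)$ on the side away from $v$. By the above,
\[
\Omega(\Gamma_e)=\Delta_a\sqcup\Delta_{\bar a},\qquad \Omega(\Gamma_v)=\bigsqcup_{a\text{ starts at }v}\Delta_a .
\]
Say that $b$ \emph{follows} $a$ if $b$ starts where $a$ ends and $b\ne\bar a$. The discs $\Delta_b$ with $b$ following $a$ are disjoint and fill $\Delta_a$ up to a null set.

Let $P_e\colon\cD\to L_e$ be the orthogonal projection. Define
\[
D\colon\bigoplus_vL_v\to\bigoplus_eL_e,\qquad (Du)_e=P_eu_v-P_eu_w,
\]
where $v$ and $w$ are the ends of $e$ lying over $M_1$ and $M_2$. This operator is bounded. Indeed, if $a$ starts at $v$, then $P_eu_v$ and $u_v$ have the same differential on $\Delta_a$. Moreover, the energies of an element of $L_e$ on the two sides of the limit set are comparable, by quasiconformal reflection and Dirichlet's principle. The constant is uniform since there are finitely many orbits of edges. Thus $\sum_{e\ni v}\|P_eu_v\|^2\le C\|u_v\|^2$.

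We claim that $\ld D=0$. The map $\db$ identifies both the source and the target of $D$ unitarily with $\bigoplus_a\bA(\Delta_a)$. It turns $P_e$ into the sum of the Bergman projections $\Pi_a$ and $\Pi_{\bar a}$ onto $\bA(\Delta_a)$ and $\bA(\Delta_{\bar a})$. Hence
\[
(D\psi)_a=\pm(\psi_a-(S\psi)_a),\qquad (S\psi)_a=\Pi_a\sum_{b\text{ follows }a}\psi_b,
\]
where the sign depends only on the type of the origin of $a$. The adjoint $S^*$ restricts a form on $\Delta_a$ to the discs which follow $a$. So $S^{*n}$ restricts it to the disjoint discs reached from $a$ by non-backtracking paths of length $n$. None of these is indexed by $a$, so the diagonal blocks of $S^n$ vanish. Also $S^{*n}$ is a contraction on each summand $\bA(\Delta_a)$, so the diagonal blocks of $S^nS^{*n}$ are contractions. The $G$-trace is the sum of the traces of the diagonal blocks over representatives of the orbits of oriented edges. Therefore $\tr S^n=0$ and $\tr(S^nS^{*n})\le\tr1$. Lemma~\ref{lem:brown} proves the claim.

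Now pass to compact cores, and let $p\colon H^1(M_1)\oplus H^1(M_2)\to H^1(F)$ be the Mayer--Vietoris map. Since $N$ is acyclic, (T2) gives
\[
T(M_1)+T(M_2)=T(N)+T(F)-\ld p .
\]
We have $\Omega(\Gamma_v)\subset\Omega(\Gamma_e)$ for $v\in e$. So measures chosen for $\Gamma_v$ may also be used for $\Gamma_e$, and Lemma~\ref{lem:sample} gives $p\circ\bigoplus j_v=(\bigoplus j_e)\circ D$. Taking determinants,
\[
\ld p+\ld j_{\Gamma_1}+\ld j_{\Gamma_2}=\textstyle\sum_k\ld j_{Q_k}.
\]
The second formula follows from the last two displays and $T(N)=\Vol(N)/6\pi$.
\end{proof}

\begin{cor}\label{cor:geod}
Let $W$ be a connected oriented hyperbolic 3-manifold of finite volume with totally geodesic boundary, and let $\Gamma$ be its holonomy group. Then $T(\Gamma)=\Vol(W)/6\pi$ and $V_R(\Gamma)=\Vol(W)$.
\end{cor}

\begin{proof}
If the boundary is empty, this is (T4). Otherwise apply Proposition~\ref{prop:glue} to the double of $W$. The groups $Q_k$ are Fuchsian and contribute nothing, by \eqref{eq:fuchs}. The groups $\Gamma_1$ and $\Gamma_2$ are conjugate by a reflection.
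\end{proof}

\subsection{The formula and the defect}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:herr} the pair $(M,R_-)$ is acyclic. Cut $M$ as in Section~\ref{sub:sut}. For each cutting surface $\Sigma$, the pair $(\Sigma,\Sigma\cap R_-)$ is acyclic with $T=0$, by (T4). So by Mayer--Vietoris every pair $(W,W\cap R_-)$ is acyclic, and
\[T(M,R_-)=\sum_WT(W,W\cap R_-).\]
Annuli and tori in $W\cap R_-$ may be discarded, again by (T4). Seifert pieces therefore contribute zero. If $W$ is an $I$-bundle, acyclicity gives $\chi(W)=\chi(W\cap R_-)$. Then $W$ is a product with exactly one end in $R_-$, and it contributes zero. A hyperbolic piece contributes $\Vol(W)/6\pi+\ld K_W$, by Proposition~\ref{prop:pair} and Corollary~\ref{cor:geod}. This proves the formula.

Suppose that $\partial_0W\ne\emptyset$, and put $\Gamma=\pi_1(W)$. The source and target of $K_W$ have the same dimension $d=|\chi(R_+\cap W)|/2$, so $d>0$. The kernel of $K_W$ is holomorphic in both variables, and therefore
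\[
\tr(K_W^*K_W)=\int_{(\Omega_-\times\Omega_+)/\Gamma}\frac{dA(z)\,dA(w)}{\pi^2|z-w|^4}.
\]
Let $\Delta$ be a disc of $\Omega_+$, and let $\lambda^2dA$ be the hyperbolic area element of the complementary disc $\Delta^*$. A direct computation gives
\[
\int_\Delta\frac{dA(w)}{\pi^2|z-w|^4}=\frac{\lambda(z)^2}{4\pi}\qquad(z\in\Delta^*).
\]
The normal geodesics identify $\Delta^*$ isometrically with the plane spanned by $\partial\Delta$, which is a boundary plane of $\widetilde W$. Such a geodesic ends in $\Omega_-$ exactly when it next meets $\partial\widetilde W$ in a lift of $R_-$. Now integrate over $z\in\Omega_-/\operatorname{Stab}(\Delta)$ and sum over representatives $\Delta$. The positive geodesic boundary has area $4\pi d$, so we obtain
\[
\tr(K_W^*K_W)=\theta(W)\,d.
\]
By Jensen's inequality, $\ld K_W=\frac12\tr\log(K_W^*K_W)\le\frac d2\log\theta(W)$. The group $\Gamma$ is not Fuchsian, so $\Delta^*$ contains a translate of $\Delta$. Hence $\theta(W)<1$.
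\end{proof}

\begin{rem}
The same computation for all of $K$ shows that the unitarity of $K$ contains Basmajian's identity \cite{Bj} for the area of $\partial_0W$.
\end{rem}

\section{Renormalized volume}\label{sec:VR}

\begin{lemma}\label{lem:var}
The number $c(\Gamma)=T(\Gamma)-V_R(\Gamma)/6\pi$ depends only on the pared manifold $(M,P)$.
\end{lemma}

\begin{proof}
Two Kleinian groups with the same pared manifold are quasiconformally conjugate \cite{Ma}. We may take the Beltrami coefficient to be smooth with compact support on $\Omega/\Gamma$. It therefore suffices to show that $c$ has derivative zero along a family $\Gamma_t=f_t\Gamma f_t^{-1}$, where $f_t$ has such a coefficient $\mu_t=t\mu+O(t^2)$.

Composition with $f_t^{-1}$ is an automorphism of $\cD$ taking $Z_\Gamma$ to $Z_{\Gamma_t}$. It induces an isomorphism $\Phi_t\colon L_\Gamma\to L_{\Gamma_t}$. Since $f_t$ is a diffeomorphism on $\Omega$, we may use it to transport the measures $m_p$. This gives $j_{\Gamma_t}\Phi_t=j_\Gamma$, and so $T(\Gamma_t)=T(\Gamma)+\ld\Phi_t$.

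By the chain rule,
\[
\|u\circ f_t^{-1}\|^2=2\int\frac{|u_{\bar z}-\mu_tu_z|^2}{1-|\mu_t|^2}\,dA
=\|u\|^2-4t\real\int\mu\,u_z\,\overline{u_{\bar z}}\,dA+O(t^2)\|u\|^2 .
\]
For $u\in L_\Gamma$, the number $\|\Phi_tu\|^2$ is the minimum of this form on $u+Z_\Gamma$. Since $u\perp Z_\Gamma$, taking the minimum affects only the error term. Identify $L_\Gamma$ with $\bA(\Omega)$, and let $\Pi$ be the Bergman projection onto this space. Then, in operator norm,
\[\Phi_t^*\Phi_t=1-2t\real(\Pi\mu K)+O(t^2).\]
If $k(z,w)$ is the holomorphic kernel of $K$, it follows that
\begin{equation}\label{eq:var}
\frac{d}{dt}\Big|_{t=0}T(\Gamma_t)=-\real\tr(\Pi\mu K)=-\real\int_{\Omega/\Gamma}\mu(z)\,k(z,z)\,dA.
\end{equation}

The operator $K$ is the principal value integral with kernel $-1/\pi(z-w)^2$. On the unit disc, this integral applied to an antiholomorphic function vanishes inside the disc. Let $\Delta$ be a component of $\Omega$ with Riemann map $g$. By a change of variables, the kernel $g'(z)g'(w)/(g(z)-g(w))^2$ on $\Delta\times\Delta$ annihilates $\bA(\Delta)$. Hence for $z,w\in\Delta$,
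\[
k(z,w)=\frac1\pi\left(\frac{g'(z)g'(w)}{(g(z)-g(w))^2}-\frac1{(z-w)^2}\right),\qquad k(z,z)=\frac{Sg(z)}{6\pi}.
\]
Now compare \eqref{eq:var} with (V2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:VR}]
We must show that $c(\Gamma)=0$. By (T4) we may assume that $\Omega\neq\emptyset$. By Lemma~\ref{lem:var} and \eqref{eq:fuchs}, $c$ vanishes on all quasi-Fuchsian groups. By Lemma~\ref{lem:var} and Corollary~\ref{cor:geod}, it vanishes whenever the pared manifold has a metric with totally geodesic boundary.

Let $(M,P)$ be the pared manifold of $\Gamma$. By a theorem of Myers \cite{My}, the mirror image of $M$ contains a knot whose exterior $M'$ is irreducible, boundary-irreducible, atoroidal and anannular. Let $P'$ be the mirror image of $P$ together with the new torus. Then $(M',P')$ is an acylindrical pared manifold. So it has a metric with totally geodesic boundary \cite{Ka}, and $c(M',P')=0$.

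Glue $M$ to $M'$ along $F=\partial_0M$. As $(M',P')$ is acylindrical, the result $N$ is atoroidal, and it is hyperbolic of finite volume by Thurston's theorem \cite{Ka}. The components of $F$ have no accidental parabolics in $N$, since they have none in $M$ or in $M'$. They are not virtual fibers, since $M'$ is not an $I$-bundle. So they are quasi-Fuchsian, by the theorem of Thurston and Bonahon. The two sides give Kleinian groups with pared manifolds $(M,P)$ and $(M',P')$. Proposition~\ref{prop:glue} now gives
\[c(M,P)+c(M',P')=\textstyle\sum_kc(Q_k)=0.\qedhere\]
\end{proof}

\section{The doubling inequality}\label{sec:double}

\subsection{An inequality for determinants}
Let $\cM$ be a von Neumann algebra with a faithful normal finite trace. Let $\cM_1,\cM_2\subset\cM$ be subalgebras containing a subalgebra $\cB$, and let $E\colon\cM\to\cB$ be the trace preserving conditional expectation. Assume that $\cM_1$ and $\cM_2$ are \emph{free over} $\cB$. This means that alternating products of elements of $\cM_1\cap\ker E$ and $\cM_2\cap\ker E$ lie in $\ker E$. For a positive invertible $x\in\cM_i$ put
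\[
\varphi(x)=\inf_m\big(2\ld(x+m)-\ld(2m)\big),
\]
where $m$ runs through the positive invertible elements of $\cB$.

\begin{prop}\label{prop:free}
Let $x\in\cM_1$ and $y\in\cM_2$ be positive and invertible. Then
\[\ld(x+y)\ge\tfrac12\varphi(x)+\tfrac12\varphi(y).\]
If there is a trace preserving isomorphism $\cM_1\to\cM_2$ which fixes $\cB$ and takes $x$ to $y$, then $\ld(x+y)=\varphi(x)$.
\end{prop}

\begin{proof}
\emph{Step 1: a fixed point.} Choose $\varepsilon>0$ with $x,y\ge\varepsilon$. For positive $\omega\in\cB$ put $h_x(\omega)=E\big((x+\omega)^{-1}\big)^{-1}-\omega$. Let $\cM$ act on $L^2(\cM)$ from the left. The inverse of a compression of $(x+\omega)^{-1}$ is a Schur complement of $x+\omega$. So for $\xi\in L^2(\cB)$,
\[
\langle h_x(\omega)\xi,\xi\rangle=\min_{\zeta\perp L^2(\cB)}\big(\langle x(\xi+\zeta),\xi+\zeta\rangle+\langle\omega\zeta,\zeta\rangle\big).
\]
Thus $h_x$ is order preserving and $\varepsilon\le h_x\le\|x\|$. It is also strongly continuous on bounded sets. The iterates of $h_y\circ h_x$ starting at $\varepsilon$ therefore increase to a fixed point $\omega_1$. With $\omega_2=h_x(\omega_1)$ we get
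\[
E\big((x+\omega_1)^{-1}\big)=E\big((y+\omega_2)^{-1}\big)=(\omega_1+\omega_2)^{-1}.
\]
In the symmetric case $h_x=h_y$, and by iterating $h_x$ alone we can take $\omega_1=\omega_2$.

Multiply $x$, $y$ and $\omega_i$ on the left and right by $(\omega_1+\omega_2)^{-1/2}$. This changes $\ld(x+y)$, $\varphi(x)$ and $\varphi(y)$ by the same constant. So we may assume that $\omega_1=w$ and $\omega_2=1-w$, where both are positive and invertible.

\emph{Step 2: a factorization.} Put $q=(x+w)^{-1}=1+a$ and $(y+1-w)^{-1}=1+b$. Then $E(a)=E(b)=0$ and
\[
x+y=(1+a)^{-1}(1-ab)(1+b)^{-1}.
\]
By freeness $\tr(ab)^n=0$ for $n\ge1$. Applying $E$ to $qwq\le q$ gives $E(awa)\le1-w$. In the same way $E(b(1-w)b)\le w$. In the expression $E((ba)^nw(ab)^n)$, freeness allows us to replace the innermost product by its expectation. Doing so repeatedly gives $E((ba)^nw(ab)^n)\le w$. Since $w$ is invertible, Lemma~\ref{lem:brown} applies to $ab$, and
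\begin{equation}\label{eq:bethe}
\ld(x+y)=\ld(x+w)+\ld(y+1-w).
\end{equation}

\emph{Step 3: convexity.} Let $u_t=u_0e^{tH}$, where $u_0\in\cB$ is positive and invertible and $H\in\cB$ is self-adjoint and commutes with $u_0$. Then $t\mapsto\ld(x+u_t)$ is convex. Indeed, its second derivative is $\tr(\pi_tH(1-\pi_t)H)$, where $\pi_t=u_t^{1/2}(x+u_t)^{-1}u_t^{1/2}$ lies between $0$ and $1$.

In the symmetric case $w=\frac12$. For any self-adjoint $H\in\cB$, the convex function $2\ld(x+\frac12e^{tH})-t\tr H$ has derivative $\tr(qH)-\tr H=0$ at $t=0$. So $\varphi(x)=2\ld(x+\frac12)$. By \eqref{eq:bethe} this equals $\ld(x+y)$.

\emph{Step 4: the inequality.} For positive invertible $z$ we have $\ld z\le\ld E(z)$; reduce to $E(z)=1$ and use $\log z\le z-1$. Let $s\in\cB$ be positive or negative, with $w+s$ positive and invertible. Since $E(q)=1$,
\[
\ld(x+w+s)-\ld(x+w)=\ld\big(1\pm|s|^{1/2}q|s|^{1/2}\big)\le\ld(1+s).
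\]
Put $n_+=\max(w,1-w)$, $n_-=\min(w,1-w)$ and $m=(n_+n_-)^{1/2}=(w(1-w))^{1/2}$. Apply the last inequality to $s_\pm=n_\pm-w$, and note that $(1+s_+)(1+s_-)=2(1-w)$. With Step 3 this gives
\[
\ld(x+m)\le\tfrac12\ld(x+n_+)+\tfrac12\ld(x+n_-)\le\ld(x+w)+\tfrac12\ld\big(2(1-w)\big).
\]
Symmetrically, $\ld(y+m)\le\ld(y+1-w)+\frac12\ld(2w)$. Adding these and using \eqref{eq:bethe}, we obtain
\[\ld(x+m)+\ld(y+m)-\ld(2m)\le\ld(x+y).\]
The left-hand side is at least $\frac12\varphi(x)+\frac12\varphi(y)$.
\end{proof}

\subsection{Doubles}

\begin{proof}[Proof of Theorem~\ref{thm:double}]
The components of $D_FM_i$ are admissible. So the pairs $(D_FM_i,R_-)$ are acyclic by Theorem~\ref{thm:herr}. By Mayer--Vietoris, the cohomology of $(M_i,R_-\cap M_i)$ lies in degree one and has dimension $\frac12\dim H^1(F)$.

Let $G=\pi_1(M)$ act on the Bass--Serre tree of $F$. With coefficients in $\ell^2(G)$, the module $H^1(F)$ is a sum $\bigoplus_e\cH_e$ over the edges. Let $\cM$ be its algebra of $G$-endomorphisms, and let $\cB$ be the subalgebra preserving each $\cH_e$. Then $E$ takes the diagonal part. Let $\cM_i$ be the subalgebra preserving $\bigoplus_{e\ni v}\cH_e$ for every vertex $v$ over $M_i$. An alternating product of elements with zero diagonal moves along non-backtracking paths, so it has zero diagonal. Thus $\cM_1$ and $\cM_2$ are free over $\cB$. The inclusion $\cB\subset\cM_i$ and its trace depend only on the pair $(M_i,F)$.

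Let $r_i\colon H^1(M_i,R_-\cap M_i)\to H^1(F)$ be the restriction, and put $x_i=r_ir_i^*\in\cM_i$. The Mayer--Vietoris map $p=(r_1,-r_2)$ satisfies $pp^*=x_1+x_2$. The same construction for $D_FM_i$, summed over its components, produces two free copies $x_i,x_i'$ of $x_i$. By (T2),
\begin{equation}\label{eq:dbl}
T(D_FM_i,R_-)=2T(M_i,R_-\cap M_i)-T(F)+\tfrac12\ld(x_i+x_i').
\end{equation}
In particular $\ld(x_i+x_i')$ is finite. By both parts of Proposition~\ref{prop:free}, for $\varepsilon>0$,
\[
\ld(x_1+x_2+2\varepsilon)\ge\tfrac12\sum_i\varphi(x_i+\varepsilon)=\tfrac12\sum_i\ld(x_i+x_i'+2\varepsilon).
\]
Letting $\varepsilon\to0$ gives
\begin{equation}\label{eq:amgm}
\ld(x_1+x_2)\ge\tfrac12\ld(x_1+x_1')+\tfrac12\ld(x_2+x_2')>-\infty .
\end{equation}
So $p$ has dense image. Its source and target have the same dimension, so it is a weak isomorphism. Hence $(M,R_-)$ is acyclic, and $M$ is taut by Theorem~\ref{thm:herr}. By (T2),
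\[
T(M,R_-)=\sum_iT(M_i,R_-\cap M_i)-T(F)+\tfrac12\ld(x_1+x_2).
\]
Together with \eqref{eq:dbl} and \eqref{eq:amgm} this proves the theorem.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
We first note that $T(X,R_-)\ge0$ for every admissible taut $X$. If $R_+$ and $R_-$ are both non-empty, then $X$ is obtained from $R_-\times I$ by attaching handles of index one and two, and (T1) applies. Otherwise $\chi(R_\pm)=0$, and $T(X,R_-)=\Vol(X)/6\pi$ by Theorem~\ref{thm:main}.

The double $D_FM_2$ has $R_\pm=\emptyset$. So it is taut, with $T=\Vol(D_FM_2)/6\pi$. The lower bound now follows from Theorem~\ref{thm:double}, and the upper bound from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Let $R$ be a closed surface of genus $g\ge2$, and let $H$ be a handlebody of genus two with boundary $F$. Put $Y_0=(R\times[0,1])\,\#\,H$, so that $\partial Y_0=R_+\sqcup R_-\sqcup F$. There is a map $Y_0\to R$ which is a homeomorphism on $R_\pm$ and constant on $F$. By \cite{My}, $Y_0$ contains a null-homotopic knot whose exterior is hyperbolic with totally geodesic boundary and one cusp. Apply Thurston's Dehn filling theorem to the double of this exterior. It shows that a long filling $Y$ is compact and hyperbolic with totally geodesic boundary. The group of the cusp maps trivially to $\pi_1(R)$. So we still have a map $Y\to R$ with the same restriction to the boundary.

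We claim that $D_FY$ is taut. Map its two halves to the two summands of $R\vee R$. A surface $\Sigma$ homologous to the positive or negative boundary of $D_FY$ has degree $\pm1$ over both summands. By pulling back the cup product, a component of $\Sigma$ with non-zero degree over one summand has genus at least $g$. A component with non-zero degree over both has genus at least $2g$. In either case $\chi_-(\Sigma)\ge4g-4$, which proves the claim.

Let $Y'$ be the double of $Y$ along $R_+\cup R_-$. Its boundary consists of two isometric copies of $F$. Glue $k$ copies of $Y'$ in a row by reflections, and call the result $B_k$. Attach a copy of $Y$ or its mirror image to each end of $B_k$, again by a reflection. This gives a compact hyperbolic manifold $X_k$ of volume $(2k+2)\Vol(Y)$. Its totally geodesic boundary consists of two copies of $R_+$ and two copies of $R_-$. Apply Corollary~\ref{cor:two} with $M_2=B_k$, so that $D_FM_1$ consists of two copies of $D_FY$. By Theorem~\ref{thm:double} the manifold $X_k$ is taut, and
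\[
\frac{2k\Vol(Y)}{6\pi}\le T(X_k,R_\pm)\le\frac{(2k+2)\Vol(Y)}{6\pi}.
\]
The argument is symmetric in the two signs. This proves the first statement.

Let $N_k$ be the double of $X_k$ along its boundary. Let $\phi_k$ be dual to $R_+\cup R_-$, with the sutured orientation. This surface is norm minimizing \cite[Lemma 3.7]{Ga}, and no collection of its components is null-homologous. In particular $\phi_k$ has Thurston norm $8g-8$. By \cite[Theorem 1.1]{Du}, the logarithm of the leading coefficient is the relative torsion of the manifold cut along this surface. Hence
\[
\log C(N_k,\phi_k)=T(X_k,R_-)+T(X_k,R_+)=\frac{\Vol(N_k)}{6\pi}+O(1).\qedhere
\]
\end{proof}

\begin{thebibliography}{BBVW}

\bibitem[AST]{AST} I. Agol, P. Storm and W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. 20 (2007).

\bibitem[Ah]{Ah} L. Ahlfors, \emph{Fundamental polyhedrons and limit point sets of Kleinian groups}, Proc. Nat. Acad. Sci. USA 55 (1966).

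\bibitem[Bj]{Bj} A. Basmajian, \emph{The orthogonal spectrum of a hyperbolic manifold}, Amer. J. Math. 115 (1993).

\bibitem[Bs]{Bs} H. Bass, \emph{The Ihara--Selberg zeta function of a tree lattice}, Internat. J. Math. 3 (1992).

\bibitem[BMS]{BMS} S. Belinschi, T. Mai and R. Speicher, \emph{Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem}, J. Reine Angew. Math. 732 (2017).

\bibitem[BFH]{BFH} F. Ben Aribi, S. Friedl and G. Herrmann, \emph{The leading coefficient of the $L^2$-Alexander torsion}, arXiv:1806.10965.

\bibitem[Bo]{Bo} F. Bonahon, \emph{Geometric structures on 3-manifolds}, in: Handbook of Geometric Topology, North-Holland, 2002.

\bibitem[BBVW]{BBVW} M. Bridgeman, K. Bromberg, F. Vargas Pallete and Y. Wang, \emph{Universal Liouville action as a renormalized volume and its gradient flow}, arXiv:2311.18767.

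\bibitem[Br]{Br} L. G. Brown, \emph{Lidskii's theorem in the type II case}, in: Geometric Methods in Operator Algebras (Kyoto, 1983), Longman, 1986.

\bibitem[CFW]{CFW} D. Calegari, M. Freedman and K. Walker, \emph{Positivity of the universal pairing in 3 dimensions}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Do]{Do} J. Dodziuk, \emph{De Rham--Hodge theory for $L^2$-cohomology of infinite coverings}, Topology 16 (1977).

\bibitem[Du]{Du} J. Duan, \emph{Guts determine the leading coefficients of $L^2$-Alexander torsions}, arXiv:2311.04115.

\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

\bibitem[GMR]{GMR} C. Guillarmou, S. Moroianu and F. Rochon, \emph{Renormalized volume on the Teichm\"uller space of punctured surfaces}, arXiv:1504.04721.

\bibitem[Gu]{Gu} L. Gurvits, \emph{Unleashing the power of Schrijver's permanental inequality with the help of the Bethe approximation}, arXiv:1106.2844.

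\bibitem[Ha]{Ha} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem[He]{He} G. Herrmann, \emph{Sutured manifolds and $\ell^2$-Betti numbers}, arXiv:1804.09519.

\bibitem[Ka]{Ka} M. Kapovich, \emph{Hyperbolic Manifolds and Discrete Groups}, Birkh\"auser, 2001.

\bibitem[KS]{KS} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized volume of hyperbolic 3-manifolds}, Comm. Math. Phys. 279 (2008).

\bibitem[Li]{Li} Y. Liu, \emph{Degree of $L^2$-Alexander torsion for 3-manifolds}, Invent. Math. 207 (2017).

\bibitem[L\"u]{Lu} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem[LS]{LS} W. L\"uck and T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999).

\bibitem[Luo]{Luo} Y. Luo, \emph{Renormalized volume, generalized Loewner energy, and Grunsky determinant of multiply connected domains}, arXiv:2611.16503.

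\bibitem[Ma]{Ma} A. Marden, \emph{The geometry of finitely generated Kleinian groups}, Ann. of Math. 99 (1974).

\bibitem[MT]{MT} A. McIntyre and L.-P. Teo, \emph{Holomorphic factorization of determinants of Laplacians using quasi-Fuchsian uniformization}, arXiv:math/0605605.

\bibitem[My]{My} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Math. Proc. Cambridge Philos. Soc. 114 (1993).

\bibitem[Sc96]{Sc96} T. Schick, \emph{Analysis on $\partial$-manifolds of bounded geometry, Hodge--de Rham isomorphism and $L^2$-index theorem}, thesis, Mainz, 1996.

\bibitem[Sc01]{Sc01} T. Schick, \emph{$L^2$-determinant class and approximation of $L^2$-Betti numbers}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem[Sf]{Sf} M. Schiffer, \emph{The Fredholm eigen values of plane domains}, Pacific J. Math. 7 (1957).

\bibitem[TT]{TT} L. Takhtajan and L.-P. Teo, \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. 183 (2006).

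\bibitem[Vo]{Vo} D. Voiculescu, \emph{The coalgebra of the free difference quotient and free probability}, Internat. Math. Res. Notices (2000).

\end{thebibliography}
\end{document}
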